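\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{rmconj}{Tight Reverse Minkowski Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Samorodnitsky-type inequality for lattices with the optimal exponent,\\
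with applications to lattice codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Samorodnitsky's inequality bounds the weight enumerator of a linear code by the sizes of its shortened subcodes. Its Euclidean counterpart is the reverse Minkowski problem, which asks to bound the Gaussian mass $\theta_L(t)=\sum_{x\in L}e^{-\pi t|x|^2}$ of a lattice by the determinants of its sublattices. Regev and Stephens-Davidowitz conjectured that if all these determinants are at least $1$, then $\theta_L(t)\le\theta_{\Z^n}(t)$ for every $t>0$, where $n$ is the rank.

We prove that, under this hypothesis,
\[
\theta_L(t)\le\bigl(1+2.0007\,e^{-\pi t}\bigr)^n
\]
for all $n$ and all $t\ge1$. The exponent $\pi$ is optimal, and the coefficient cannot be less than $2$. In particular, the conjectured inequality holds in every dimension and at every scale once $L$ is dilated by $1.0001$. The proof rests on a monotonicity formula for a flow of quadratic forms. As consequences, we bound the list size, the decoding error probability and the flatness factor of lattice codes.
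\end{abstract}

\section{Introduction}

The applications of Samorodnitsky's inequality~\cite{Sam19} to coding theory~\cite{HSS21,AHO25} go through a bound on weight enumerators. In the form given by Abawonse, H\k{a}z{\l}a and O'Donnell~\cite{AHO25}, it says that every linear code $\mathcal C\subseteq\mathbb F_k^n$ satisfies
\begin{equation}\label{eq:codes}
\log\sum_{x\in\mathcal C}\Bigl(\frac{k^\lambda-1}{k-1}\Bigr)^{\wt(x)}
\le\EE_{S}\,\log\bigl|\{x\in\mathcal C:\supp x\subseteq S\}\bigr|\;,
\end{equation}
where $S$ contains each coordinate independently with probability $\lambda$. Thus a code can have many light words only if it has large subcodes with small support.

This paper is about the same phenomenon over the alphabet $\R$, where linear codes become lattices. The weight enumerator becomes the \emph{Gaussian mass}
\[
\theta_L(t)\coloneqq\sum_{x\in L}e^{-\pi t|x|^2}\;,
\]
and a large subcode with small support becomes a sublattice with small determinant. Call a lattice \emph{weakly stable} if each of its sublattices has determinant at least $1$. Regev and Stephens-Davidowitz~\cite{RS24} asked whether $\Z^n$, which corresponds to uncoded transmission, is the worst such lattice.

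\begin{rmconj}
If $L$ is a weakly stable lattice of rank $n$, then $\theta_L(t)\le\theta_{\Z}(t)^n$ for every $t>0$.
\end{rmconj}

Here $\theta_\Z(t)=1+2e^{-\pi t}+2e^{-4\pi t}+\cdots$, and $\theta_\Z(t)=t^{-1/2}\theta_\Z(1/t)$. We prove the conjecture with $\theta_\Z$ replaced by the function
\begin{equation}\label{eq:Theta}
\Theta(t)\coloneqq
\begin{cases}
1+\mu e^{-\pi t}&\text{if }t\ge1,\\
t^{-1/2}\,\Theta(1/t)&\text{if }t<1,
\end{cases}
\qquad
\mu\coloneqq\frac{e^\pi}{4\pi-1}=2.00068\ldots
\end{equation}

\begin{theorem}\label{thm:main}
Every weakly stable lattice $L$ of rank $n$ satisfies
\begin{equation}\label{eq:main}
\theta_L(t)\le\Theta(t)^n\qquad\text{for all }t>0\;.
\end{equation}
More generally, every lattice $L$ with canonical lengths $r_1\le\dots\le r_n$ satisfies
\begin{equation}\label{eq:main-general}
\theta_L(t)\le\prod_{i=1}^n\Theta(tr_i^2)\qquad\text{for all }t>0\;.
\end{equation}
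\end{theorem}

The canonical lengths are defined in Section~\ref{sec:induction}. They depend only on the determinants of sublattices, and $L$ is weakly stable exactly when $r_1\ge1$.

Theorem~\ref{thm:main} does not settle the conjecture, since $\Theta$ is slightly larger than $\theta_\Z$. The next statement measures the difference. Its constants depend on neither $n$ nor $t$.

\begin{corollary}\label{cor:dilation}
Let $L$ be weakly stable of rank $n$. Then
\begin{align*}
\theta_{1.0001\,L}(t)&\le\theta_{\Z^n}(t)&&\text{for all }t>0,\\
\log\theta_L(t)&\le1.00035\,\log\theta_{\Z^n}(t)&&\text{for all }t\ge1.
\end{align*}
\end{corollary}

The theorem can also be put in the shape of~\eqref{eq:codes}, with a random scale in place of a random set of coordinates.

\begin{corollary}\label{cor:sam}
Let $R$ be a positive random variable with $\Pr[R^2>t]=-2t\Theta'(t)/\Theta(t)$. Then every lattice $L$ satisfies
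\[
\log\sum_{x\in L}e^{-\pi|x|^2}\le\EE_R\,\log\max_{M\subseteq L}\frac{R^{\rank M}}{\det M}\;,
\]
where $M$ ranges over all sublattices and $\det\{0\}=1$.
\end{corollary}

\subsection{Reverse Minkowski theorems}

The first result of this kind was conjectured by Dadush (see~\cite{DR16}) and proved by Regev and Stephens-Davidowitz~\cite{RS24}. It states that $\theta_L(t)\le3/2$ for weakly stable $L$ and $t=100(\log n+2)^2$. Letwin, Reis and Rothvoss~\cite{LRR26} recently gave a stronger reverse Minkowski theorem. They compare the torus with a strongly log-concave measure, which characterizes weak stability up to a universal dilation. Our aim is the sharp constant. For example, Theorem~\ref{thm:main} gives $\theta_L(t)\le3/2$ as soon as $t\ge\max\{1,\frac1\pi\log(5n)\}$, while $\Z^n$ requires $t\ge\frac1\pi\log(4n)$.

\paragraph{Exact results.}
The conjectured inequality is proved in~\cite{RS24} for extreme values of $t$, with thresholds that depend on $n$. Its analogue for the Epstein zeta function is due to Eisenberg, Regev and Stephens-Davidowitz~\cite{ERS22}. Kominers proved the inequality for integral unimodular lattices of rank at most $32$~\cite{Kom26a} and for lattices built from binary self-dual codes~\cite{Kom26b}. Further families are treated by Shi, Dai and Sol\'e~\cite{SDS26}. Every integral lattice is weakly stable, so Theorem~\ref{thm:main} applies to all of them.

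\paragraph{Borrowed ideas.}
Maximizing over stable lattices and splitting the other lattices by induction is the scheme of Shapira and Weiss~\cite{SW16} and of~\cite{RS24}. The positivity in Lemma~\ref{lem:cumulant} comes from passing to the sum and the difference of two independent samples. This device goes back to Ginibre~\cite{Gin70}, and Regev and Stephens-Davidowitz~\cite{RS17} used it to prove a fourth moment inequality for lattice Gaussians. The new ingredients are the flow and the monotonicity formula in Section~\ref{sec:rate}.

\subsection{Applications to lattice codes}

As with~\eqref{eq:codes}, the first consequence is a bound on the weight distribution. Write
\[
H(\delta)\coloneqq-\delta\log\delta-(1-\delta)\log(1-\delta)+\delta\log\mu\;.
\]
All logarithms are natural.

\begin{theorem}\label{thm:count}
Let $L\subset\R^n$ be weakly stable and $0<\delta\le\frac1{4\pi}$. Every Euclidean ball of radius $\sqrt{\delta n}$ contains at most $e^{nH(\delta)}$ points of $L$.
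\end{theorem}

If $k=\delta n$ is an integer, then $\Z^n$ has at least $2^k\binom nk$ points of norm $\sqrt k$. The bound exceeds this number by a factor of at most $(n+1)\cdot1.00035^{k}$.

Let $G$ be a standard Gaussian vector. Denote by $P_{\mathrm B}(L,\sigma)$ the probability that $0$ is not the unique point of $L$ closest to $\sigma G$. This is the block error probability of $L$ on the Gaussian channel.

\begin{corollary}\label{cor:decoding}
Let $L\subset\R^n$ be weakly stable.
\begin{enumerate}
\item If $8\pi\sigma^2\le1$, then $P_{\mathrm B}(L,\sigma)\le\exp\bigl(\mu ne^{-1/(8\sigma^2)}\bigr)-1$.
\item If $L$ has minimum distance at least $\sqrt{\delta n}$, where $0<\delta\le\frac1{4\pi}$, then
\[
P_{\mathrm B}(L,\sigma)\le\exp\Bigl(nH(\delta)-\frac{\delta n}{8\sigma^2}\Bigr)\;.
\]
\end{enumerate}
\end{corollary}

By the first part, every sequence of weakly stable lattices has vanishing error probability when $\sigma^{-2}\ge(8+\eps)\log n$. The constant $8$ is the threshold of $\Z^n$, so it cannot be lowered.

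\paragraph{Flatness.}
The \emph{flatness factor} $\epsilon_L(\sigma)$ is the largest relative deviation of the density of $\sigma G$ modulo $L$ from the uniform density. It controls the leakage of lattice codes on the Gaussian wiretap channel~\cite{LLBS14}.

\begin{corollary}\label{cor:flat}
If the dual of $L\subset\R^n$ is weakly stable, then $\epsilon_L(1.0001\,\sigma)\le\epsilon_{\Z^n}(\sigma)$ for every $\sigma>0$.
\end{corollary}

\subsection{Proof strategy for Theorem~\ref{thm:main}}

For a positive definite matrix $A$, let $\theta_L(A)\coloneqq\sum_{x\in L}e^{-\pi x^\top Ax}$. A scalar function $\psi$ acts on $A$ through its eigenvalues $a_i$, so that $\det\psi(A)=\prod_i\psi(a_i)$. Our main technical result is a lower bound on the rate at which a Gaussian mass decays.

\begin{theorem}\label{thm:rate}
Let $L\subset\R^n$ have determinant $1$. Let $a,\alpha,\beta,\kappa>0$ and $\psi(t)\coloneqq\alpha+\beta e^{-\kappa(t-a)}$. Suppose that
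\begin{equation}\label{eq:domination}
\theta_L(A)\le\det\psi(A)\qquad\text{for all }A\succeq aI\;,
\end{equation}
with equality at $A=aI$. Then
\[
-\frac{d}{dt}\,\theta_L(t)^{1/n}\Big|_{t=a}\ge\beta\sqrt{\pi\kappa}\;.
\]
\end{theorem}

Since $-\psi'(a)=\beta\kappa$, such a function $\psi$ can be tangent to $\theta_L^{1/n}$ only if $\kappa\ge\pi$. We will see that a counterexample to Theorem~\ref{thm:main} would produce a tangency with $\kappa<\pi$.

To prove Theorem~\ref{thm:rate}, we couple $L$ to its dual $L^*$ through
\begin{equation}\label{eq:Z}
Z(T,s)\coloneqq\sum_{x\in L,\;y\in L^*}e^{-\pi a|x|^2-\pi y^\top Ty}\cos\bigl(2\pi s\langle x,y\rangle\bigr)\;.
\end{equation}
Because $\langle x,y\rangle$ is an integer, this function is symmetric about $s=1/2$. We let $T$ move from near $0$ to infinity along a suitable curve, and we let $J(s)$ be the integral of $-\partial_s\log Z$ along it. The symmetry gives $J(1/2)=0$, and a monotonicity formula bounds $J'$ from below. Together they bound $J$ from above near $s=0$. On the other hand, for small $s$ the integral is concentrated at small $T$. There $L^*$ behaves like a continuum, and~\eqref{eq:domination} bounds $J$ from below.

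For $L=\Z$, the comparison behind this argument is
\begin{equation}\label{eq:one-dim}
\sum_{k\in\Z}|k|\,e^{-\pi ak^2}\le\sum_{k\in\Z}k^2e^{-\pi ak^2}\;.
\end{equation}
It loses nothing on the terms with $|k|\le1$, which is why the exponent comes out exactly.

\subsection{Open directions}
\begin{itemize}
\item The main question is whether $\Theta$ can be replaced by $\theta_\Z$. The loss in our proof corresponds to the terms with $|k|\ge2$ in~\eqref{eq:one-dim}. For $L=\Z$ they show up at the non-integer rational values of $s$, which we do not use.
\item By Poisson summation, Theorem~\ref{thm:main} bounds the $L^1\to L^\infty$ norm of the heat semigroup on a flat torus. Samorodnitsky's inequality applies to all nonnegative functions. It would be interesting to have such a version on tori with the optimal exponent.
\end{itemize}

\subsection{Outline of the paper}
\begin{itemize}
\item Section~\ref{sec:induction} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:sam} from Theorem~\ref{thm:rate}.
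\item Section~\ref{sec:rate} proves Theorem~\ref{thm:rate}.
\item Section~\ref{sec:coding} proves Theorem~\ref{thm:count} and Corollaries~\ref{cor:decoding} and~\ref{cor:flat}.
\item The appendix contains the calculation for Corollary~\ref{cor:dilation}.
\end{itemize}

\section{Induction on the rank}\label{sec:induction}

When we write $L\subset\R^n$, the lattice has rank $n$. Its sublattices may have smaller rank, and their determinants are computed within their linear spans. We write $A\succeq B$ if $A-B$ is positive semidefinite. Poisson summation gives, for $w\in\R^n$,
\begin{equation}\label{eq:poisson}
\sum_{x\in L}e^{-\pi(x-w)^\top A(x-w)}
=\frac{1}{\det L\,\sqrt{\det A}}\sum_{y\in L^*}e^{-\pi y^\top A^{-1}y}\cos\bigl(2\pi\langle y,w\rangle\bigr)\;.
\end{equation}
In particular, the left side is largest at $w=0$.

\begin{definition}[Canonical lengths]
Consider the points $(\rank M,\log\det M)$ for all sublattices $M\subseteq L$. The lower boundary of their convex hull is the graph of a convex function on $[0,n]$. Its slope on $[i-1,i]$ is denoted by $\log r_i$, and $r_1\le\dots\le r_n$ are the \emph{canonical lengths} of $L$. The lattice is \emph{stable} if they all equal $1$.
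\end{definition}

We use two standard facts from the theory of Stuhler and Grayson~\cite{Stu76,Gra84}; see also~\cite[Section~2]{RS24}.
\begin{enumerate}
\item[(S1)] The stable lattices in $\R^n$ form a compact set, which is closed under duality.
\item[(S2)] If $r_k<r_{k+1}$, then $L$ has a primitive sublattice $M$ with canonical lengths $r_1,\dots,r_k$, such that the projection $L/M$ of $L$ orthogonally to $M$ has canonical lengths $r_{k+1},\dots,r_n$.
\end{enumerate}
In the situation of (S2), summing over the cosets of $M$ and using the remark after~\eqref{eq:poisson} gives
\begin{equation}\label{eq:split}
\theta_L(t)\le\theta_M(t)\,\theta_{L/M}(t)\;.
\end{equation}

For $2\le\kappa\le\pi$, define
\[
\Theta_\kappa(t)\coloneqq1+\frac{e^{\kappa(1-t)}}{4\kappa-1}\quad(t\ge1),
\qquad
\Theta_\kappa(t)\coloneqq t^{-1/2}\,\Theta_\kappa(1/t)\quad(t<1)\;,
\]
so that $\Theta_\pi=\Theta$.

\begin{lemma}\label{lem:model}
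The function $\Theta_\kappa$ is continuously differentiable, and $u(t)\coloneqq-2t\Theta_\kappa'(t)/\Theta_\kappa(t)$ decreases from $1$ to $0$ on $(0,\infty)$. Hence $x\mapsto\log\Theta_\kappa(e^x)$ is decreasing and convex.
\end{lemma}

\begin{proof}
For $t\ge1$ put $q\coloneqq\Theta_\kappa(t)-1\le1/7$. Then $u=2\kappa tq/(1+q)$. This equals $1/2$ at $t=1$, tends to $0$ at infinity, and satisfies $(\log u)'=1/t-\kappa/(1+q)<0$. For $t<1$ the definition gives $u(t)=1-u(1/t)$, so the two one-sided derivatives agree at $t=1$.
\end{proof}

\begin{proof}[Theorem~\ref{thm:rate} implies Theorem~\ref{thm:main}]
Fix $2\le\kappa<\pi$. We prove~\eqref{eq:main-general} with $\Theta_\kappa$ in place of $\Theta$. Letting $\kappa\to\pi$ then gives~\eqref{eq:main-general}, and~\eqref{eq:main} follows because $\Theta$ is decreasing.

Assume that the claim holds in all ranks below $n$; for $n=1$ this is vacuous. By (S2) and~\eqref{eq:split}, it holds for the lattices of rank $n$ whose canonical lengths are not all equal. The remaining lattices are multiples of stable ones. It therefore suffices to show that
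\[
\lambda\coloneqq\sup\Bigl\{\frac{\theta_L(t)^{1/n}}{\Theta_\kappa(t)}:L\subset\R^n\text{ stable},\ t>0\Bigr\}
\]
is at most $1$. Suppose that $\lambda>1$.

By~\eqref{eq:poisson}, the ratio is unchanged when $(L,t)$ is replaced by $(L^*,1/t)$, so the supremum may be taken over $t\ge1$. By compactness, the ratio tends to $1$ uniformly in $L$ as $t\to\infty$. Hence the supremum is attained at some stable $L$ and some $t=a\ge1$.

Let $A$ be positive definite with eigenvalues $a_1\le\dots\le a_n$, and let $r_1,\dots,r_n$ be the canonical lengths of $A^{1/2}L$. Whether or not these are all equal, we have
\[
\theta_L(A)=\theta_{A^{1/2}L}(1)\le\lambda^n\prod_{i}\Theta_\kappa(r_i^2)\;.
\]
Since $L$ is stable, every sublattice of $A^{1/2}L$ of rank $k$ has determinant at least $(a_1\cdots a_k)^{1/2}$. The logarithm of this bound is convex in $k$. Therefore
\[
\sum_{i\le k}\log r_i^2\ge\sum_{i\le k}\log a_i\qquad(1\le k\le n)\;,
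\]
with equality for $k=n$. In other words, $(\log a_i)$ majorizes $(\log r_i^2)$. Lemma~\ref{lem:model} and Karamata's inequality now give
\[
\theta_L(A)\le\prod_i\lambda\Theta_\kappa(a_i)\;.
\]

On $[a,\infty)$ the function $\lambda\Theta_\kappa$ has the form $\alpha+\beta e^{-\kappa(t-a)}$ with $\alpha,\beta>0$. So Theorem~\ref{thm:rate} applies, and the derivative of $\theta_L^{1/n}$ at $a$ is at most $-\beta\sqrt{\pi\kappa}$. However, the differentiable function $\theta_L^{1/n}-\lambda\Theta_\kappa$ attains its maximum over $(0,\infty)$ at $a$. Hence the same derivative equals $-\beta\kappa$. This forces $\kappa\ge\pi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sam}]
The variable $R$ exists by Lemma~\ref{lem:model}. We have $\log\Theta(r^2)=\EE(\log R-\log r)_+$, since both sides have the same derivative in $\log r$ and vanish at infinity. By the definition of the canonical lengths,
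\[
\sum_i(\log R-\log r_i)_+=\max_{M\subseteq L}\bigl(\rank M\cdot\log R-\log\det M\bigr)\;.
\]
Now apply~\eqref{eq:main-general} with $t=1$.
\end{proof}

\section{The rate of decay of a Gaussian mass}\label{sec:rate}

In this section we prove Theorem~\ref{thm:rate}. The \emph{discrete Gaussian} on a lattice $M$ with matrix $A$ gives the point $x\in M$ probability $e^{-\pi x^\top Ax}/\theta_M(A)$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\mathrm F}$ for the Frobenius norm.

Fix $L\subset\R^n$ with $\det L=1$, and fix $a>0$. Let $g\coloneqq\theta_L(a)^{1/n}\ge1$, and let $C$ be the covariance of the discrete Gaussian on $L$ with matrix $aI$. Then
\begin{equation}\label{eq:derivative}
-\frac{d}{dt}\,\theta_L(t)^{1/n}\Big|_{t=a}=\frac{\pi g\tr C}{n}\;.
\end{equation}

\paragraph{Plan for proving Theorem~\ref{thm:rate}.}
Section~\ref{sec:moments} gives two moment inequalities. Section~\ref{sec:flow} introduces a flow of matrices and the integral $J$, and Section~\ref{sec:monotone} proves the monotonicity formula. The upper and lower bounds on $J$ are in Sections~\ref{sec:upper} and~\ref{sec:lower}. The hypothesis~\eqref{eq:domination} is used only for the lower bound.

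\subsection{Moments of discrete Gaussians}\label{sec:moments}

\begin{lemma}\label{lem:covariance}
Let $K$ be the covariance of the discrete Gaussian on $M\subset\R^m$ with matrix $A$. Let $K^*$ be the covariance of the discrete Gaussian on $M^*$ with matrix $A^{-1}$. Then
\[
K=\frac1{2\pi}A^{-1}-A^{-1}K^*A^{-1}\preceq\frac1{2\pi}A^{-1}\;.
\]
\end{lemma}

\begin{proof}
Take the logarithm of~\eqref{eq:poisson} at $w=0$ and differentiate with respect to $A$.
\end{proof}

\begin{lemma}\label{lem:cumulant}
Let $y,z\in\R^n$ be linear images of the same discrete Gaussian. Put $D\coloneqq\EE yy^\top$, $N\coloneqq\EE zz^\top$ and $B\coloneqq\EE zy^\top$. Then, for every positive definite $P$,
\[
\Cov\bigl(z^\top Pz,\;y^\top P^{-1}y\bigr)\ge\Var\langle y,z\rangle-\tr(ND)+\|P^{1/2}BP^{-1/2}\|_{\mathrm F}^2\;.
\]
\end{lemma}

\begin{proof}
Replacing $(y,z)$ by $(P^{-1/2}y,P^{1/2}z)$, we may assume that $P=I$. Let $X$ be the discrete Gaussian, $M$ its lattice and $K$ its covariance. For linear functions $\ell_1,\dots,\ell_4$ of $X$, the fourth cumulant is the symmetric multilinear form
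\[
c_4(\ell_1,\ell_2,\ell_3,\ell_4)\coloneqq\EE\ell_1\ell_2\ell_3\ell_4-\EE\ell_1\ell_2\,\EE\ell_3\ell_4-\EE\ell_1\ell_3\,\EE\ell_2\ell_4-\EE\ell_1\ell_4\,\EE\ell_2\ell_3\;.
\]
It defines a bilinear form on quadratic forms by $c_4(\ell_1\ell_2,\ell_3\ell_4)\coloneqq c_4(\ell_1,\ell_2,\ell_3,\ell_4)$.

This bilinear form is positive semidefinite. Indeed, let $q(x)=x^\top Sx$ with $S$ symmetric, and let $\tilde X$ be an independent copy of $X$. Then
\[
\Cov\bigl(q(X+\tilde X),\,q(X-\tilde X)\bigr)=2\Var q(X)-4\tr(SKSK)=2c_4(q,q)\;.
\]
The map $(x,\tilde x)\mapsto(x+\tilde x,x-\tilde x)$ is a bijection from $M^2$ onto the pairs in $M^2$ that are congruent modulo $2M$. By the parallelogram law, the weight of such a pair is a product of two identical Gaussian functions. So, given their common class modulo $2M$, the vectors $X+\tilde X$ and $X-\tilde X$ are independent and identically distributed. The covariance above is therefore the variance of a conditional expectation, and is nonnegative.

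Apply this to the forms $z_iy_j-z_jy_i$ and sum over $i$ and $j$. By the symmetry of $c_4$,
\[
\sum_{i,j}c_4(z_i,z_i,y_j,y_j)\ge\sum_{i,j}c_4(z_i,y_i,z_j,y_j)\;.
\]
Written out, this is
\[
\Cov(|z|^2,|y|^2)-2\|B\|_{\mathrm F}^2\ge\Var\langle y,z\rangle-\tr(ND)-\tr(B^2)\;.
\]
It remains to use $\tr(B^2)\le\|B\|_{\mathrm F}^2$.
\end{proof}

\subsection{A flow of quadratic forms}\label{sec:flow}

Recall $Z(T,s)$ from~\eqref{eq:Z}, where $T$ is positive definite and $s\in\R$. Applying~\eqref{eq:poisson} to the sum over $x$, or to the sum over $y$, gives two expressions with positive terms:
\begin{align}
Z(T,s)&=a^{-n/2}\sum_{y,w\in L^*}e^{-\pi\mathcal H},
\qquad\mathcal H\coloneqq y^\top Ty+\frac{|w-sy|^2}{a}\;,\label{eq:Z-dual}\\
Z(T,s)&=(\det T)^{-1/2}\sum_{x,v\in L}e^{-\pi a|x|^2-\pi(v-sx)^\top T^{-1}(v-sx)}\;.\label{eq:Z-primal}
\end{align}
The terms with $y=0$ in~\eqref{eq:Z-dual} contribute $g^n$. Bounding the cosine in~\eqref{eq:Z} by $1$ gives $Z\le g^n\theta_{L^*}(T)=g^n(\det T)^{-1/2}\theta_L(T^{-1})$. Hence
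\begin{equation}\label{eq:Z-bounds}
g^n\le Z(T,s)\le K_0^n\,(\det T)^{-1/2}\,(1+\|T\|)^{n/2}\;,
\end{equation}
where $K_0$ depends only on $L$ and $a$.

Let $F\coloneqq\log Z$. Until Section~\ref{sec:lower}, expectations refer to the distribution of $(y,w)$ proportional to $e^{-\pi\mathcal H}$. Put $D(T,s)\coloneqq\EE yy^\top$, so that the gradient of $F$ in $T$ is $-\pi D$.

Fix $c>0$, and let $\mathcal P_c$ be the manifold of positive definite matrices with determinant $c^n$. For $s\in\R$ and $T_0\in\mathcal P_c$, consider the system
\begin{equation}\label{eq:flow}
\dot T=P^{-1},\qquad\dot P=-\pi D(T,s),\qquad T(0)=T_0,\qquad P(0)=c\,Z(T_0,s)^{1/n}\,T_0^{-1}\;.
\end{equation}
A dot denotes the derivative with respect to the time $\tau\ge0$.

\begin{lemma}\label{lem:flow}
The solution of~\eqref{eq:flow} exists for all $\tau\ge0$ and satisfies
\begin{equation}\label{eq:conserved}
\det P=Z(T,s)\;.
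\end{equation}
The matrix $P$ decreases to a limit $P_\infty(T_0,s)\in\mathcal P_g$, and the integral
\[
J(T_0,s)\coloneqq-\int_0^\infty(\partial_sF)(T(\tau),s)\,d\tau
\]
converges. Both limits are smooth in $(T_0,s)$. They are approached exponentially fast, locally uniformly and together with all their derivatives. The derivatives of $T(\tau)$ in $(T_0,s)$ grow at most linearly in $\tau$.
\end{lemma}

\begin{proof}
Both $\log\det P$ and $F$ have time derivative $-\pi\tr(P^{-1}D)$, and they agree at $\tau=0$. This proves~\eqref{eq:conserved}. Since $P\preceq P(0)$ and $\det P\ge g^n$, the matrix $P$ stays in a compact set of positive definite matrices. So the solution is global, and $T(\tau)\succeq\tau P(0)^{-1}$.

It follows that the terms with $y\ne0$ in~\eqref{eq:Z-dual} have exponentially small total weight as $\tau\to\infty$, also after multiplication by any polynomial in $(y,w)$. Thus $Z\to g^n$. Moreover, $D$, $\partial_sF$ and each of their derivatives in $(T,s)$ are $O(e^{-\gamma\tau})$ along the solution, for some $\gamma>0$. This holds locally uniformly in $(T_0,s)$.

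Let $\partial$ be a first derivative in $(T_0,s)$. Differentiating~\eqref{eq:flow} gives
\[
\|\partial\dot T\|=O(\|\partial P\|),\qquad\|\partial\dot P\|=O\bigl(e^{-\gamma\tau}(1+\|\partial T\|)\bigr)\;.
\]
Since $(1+\tau)e^{-\gamma\tau}$ is integrable, Gr\"onwall's inequality for $\sup_{[0,\tau]}\|\partial P\|$ shows that $\partial P$ is bounded. Hence $\partial T=O(1+\tau)$, and $\partial\dot P$ decays exponentially. Higher derivatives satisfy the same linear system with source terms. By induction these are bounded in the first equation and exponentially small in the second, so the same conclusions hold. The statements about $J$ follow by the chain rule.
\end{proof}

\subsection{The monotonicity formula}\label{sec:monotone}

Consider a smooth curve of data $(T_0(\eps),s(\eps))$, where $T_0(\eps)\in\mathcal P_c$ and $s$ is an affine function of $\eps$. In this subsection a prime denotes the total derivative in $\eps$ at fixed $\tau$. Define
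\[
z\coloneqq\frac12T'y-\frac{s'}{a}(w-sy)\;,\qquad
S\coloneqq T''+\frac{2(s')^2}{a}I\;.
\]
These are chosen so that $\mathcal H'=2\langle y,z\rangle$ and $\mathcal H''=y^\top Sy$. Consequently,
\begin{equation}\label{eq:F2}
F''=-\pi\tr(SD)+4\pi^2\Var\langle y,z\rangle\;.
\end{equation}
Let $N\coloneqq\EE zz^\top$, and define
\[
\cE(\tau)\coloneqq\tr(PS)-4\pi\tr(PN)\;.
\]

\begin{proposition}\label{prop:monotone}
The function $\cE$ is nondecreasing. Furthermore $\cE(0)\ge0$, with strict inequality if $T_0'\ne0$.
\end{proposition}

\begin{proof}
Write $Q\coloneqq P^{-1}$, $B\coloneqq\EE zy^\top$ and $\tilde B\coloneqq P^{1/2}BP^{-1/2}$. By~\eqref{eq:flow},
\[
\dot S=Q'',\qquad\dot z=\tfrac12Q'y,\qquad\dot{\mathcal H}=y^\top Qy\;.
\]
In $\tr(PN)=\EE z^\top Pz$ we differentiate $P$, then $z$, and then the distribution. This gives
\[
\dot\cE=-\pi\tr(DS)+\tr(PQ'')+4\pi^2\tr(DN)-4\pi\tr(PQ'B^\top)+4\pi^2\Cov\bigl(z^\top Pz,\;y^\top Qy\bigr)\;.
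\]
By Lemma~\ref{lem:cumulant} and~\eqref{eq:F2},
\[
\dot\cE\ge F''+\tr(PQ'')-4\pi\tr(PQ'B^\top)+4\pi^2\|\tilde B\|_{\mathrm F}^2\;.
\]
By~\eqref{eq:conserved} we have $F+\log\det Q=0$ for all $\eps$. Differentiating twice gives $F''+\tr(PQ'')=\tr(PQ'PQ')$. The lower bound is therefore a square:
\[
\dot\cE\ge\bigl\|P^{1/2}Q'P^{1/2}-2\pi\tilde B\bigr\|_{\mathrm F}^2\ge0\;.
\]

For the second claim, observe that $(y,w-sy)$ is a discrete Gaussian with matrix $T\oplus a^{-1}I$. Lemma~\ref{lem:covariance} gives
\[
4\pi N\preceq\frac12T'T^{-1}T'+\frac{2(s')^2}{a}I\;,
\]
and so $\cE\ge\tr(PT'')-\frac12\tr(PT'T^{-1}T')$. At $\tau=0$, the matrix $P$ is a positive multiple of $T^{-1}$, and $\log\det T$ does not depend on $\eps$. Hence $\tr(PT'')=\tr(PT'T^{-1}T')$ there, and
\[
\cE(0)\ge\tfrac12\tr\bigl(P(0)\,T_0'\,T_0^{-1}\,T_0'\bigr)\;.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:limit}
At any value of $\eps$ where $P_\infty'=0$,
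\[
\lim_{\tau\to\infty}\cE(\tau)=s'J'+4\pi(s')^2\tr(P_\infty C)\;.
\]
\end{lemma}

\begin{proof}
We have $\tr(PQ')=-F'=\pi\tr(DT')-s'\partial_sF$. Therefore
\[
\frac{d}{d\tau}\tr(PT')=-\pi\tr(DT')+\tr(PQ')=-s'\partial_sF\;.
\]
At $\tau=0$ the quantity $\tr(PT')$ is a multiple of $(\log\det T_0)'=0$. Hence, for all $\eps$,
\[
\tr(PT')=-s'\int_0^\tau\partial_sF\;.
\]
Differentiate this in $\eps$ and let $\tau\to\infty$. By Lemma~\ref{lem:flow}, $\tr(PT'')+\tr(P'T')\to s'J'$. If $P_\infty'=0$, then $P'$ decays exponentially while $T'$ grows at most linearly. So $\tr(PT'')\to s'J'$.

All moments of $T'y$ tend to zero, and $w$ tends to the discrete Gaussian on $L^*$ with matrix $a^{-1}I$. If $C^*$ is the covariance of the latter, then $N\to(s')^2C^*/a^2$. Finally, Lemma~\ref{lem:covariance} gives $\frac2aI-\frac{4\pi}{a^2}C^*=4\pi C$.
\end{proof}

\subsection{The upper bound on $J$}\label{sec:upper}

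We use the monotonicity formula twice. First it shows that $P_\infty$ can be prescribed, and then it bounds $J$.

\begin{proposition}\label{prop:upper}
For every $c>0$ and $0\le s\le1/2$, there is a matrix $T_0\in\mathcal P_c$ such that
\[
P_\infty(T_0,s)=gI\qquad\text{and}\qquad J(T_0,s)\le2\pi g\tr C\;.
\]
\end{proposition}

\begin{proof}
We first show that, for each $s$, the map $T_0\mapsto P_\infty(T_0,s)$ is a diffeomorphism from $\mathcal P_c$ to $\mathcal P_g$.

Suppose that its differential vanishes on some $T_0'\ne0$. Take a curve of data with this tangent and with $s$ constant. Then $\cE\ge\cE(0)>0$ by Proposition~\ref{prop:monotone}, whereas $\cE\to0$ by Lemma~\ref{lem:limit}. This is impossible, so the map is a local diffeomorphism.

Next, $P_\infty\preceq P(0)$ and~\eqref{eq:Z-bounds} bound the smallest eigenvalue of $P_\infty$:
\begin{equation}\label{eq:proper}
\lambda_{\min}(P_\infty)\le K_0\sqrt c\;\frac{(1+\|T_0\|)^{1/2}}{\|T_0\|}\;.
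\end{equation}
Thus $\|T_0\|$ is bounded on the preimage of a compact set. Since $\det T_0$ is fixed, the map is proper, and hence a covering map. Both manifolds are diffeomorphic to the space of traceless symmetric matrices, so the map is a diffeomorphism.

By the implicit function theorem, there is a smooth curve $T_0(s)$ with $P_\infty(T_0(s),s)=gI$. Put $J(s)\coloneqq J(T_0(s),s)$. Proposition~\ref{prop:monotone} and Lemma~\ref{lem:limit}, applied with $\eps=s$, give
\[
J'(s)+4\pi g\tr C\ge0\;.
\]
By~\eqref{eq:Z} we have $Z(T,s)=Z(T,1-s)$. So $\partial_sF(T,1/2)=0$ for every $T$, and $J(1/2)=0$. Integrating from $s$ to $1/2$ gives $J(s)\le4\pi g\tr C\cdot(1/2-s)$.
\end{proof}

\subsection{The lower bound on $J$}\label{sec:lower}

\begin{proposition}\label{prop:lower}
Assume the hypotheses of Theorem~\ref{thm:rate}. For small $s>0$, let $c\coloneqq s^4$, and let $T_0\in\mathcal P_c$ satisfy $P_\infty(T_0,s)=gI$. Then, as $s\to0$,
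\[
J(T_0,s)\ge2n\beta\sqrt{\pi\kappa}-o(1)\;.
\]
\end{proposition}

\begin{proof}
Implied constants may depend on $L$, $a$ and $\psi$, which stay fixed. We call a quantity \emph{negligible} if it is $O(s^m)$ for every $m$. We split the integral at $\tau_1\coloneqq s^{1/(4n)}$, and write $T_1\coloneqq T(\tau_1)$ and $P_1\coloneqq P(\tau_1)$.

\paragraph{Size of the solution.}
By~\eqref{eq:proper} we have $\|T_0\|=O(s^2)$. Moreover $P\succeq gI\succeq I$, so $0\preceq\dot T\preceq I$. Hence, for small $s$ and $0\le\tau\le\tau_1$,
\begin{equation}\label{eq:size1}
\|T\|\le2\tau_1,\qquad\|T^{-1}\|\le\|T_0^{-1}\|\le\frac{\|T_0\|^{n-1}}{c^n}\le s^{-4n}\;.
\end{equation}
On this interval $Z=O\bigl((\det T)^{-1/2}\bigr)$ by~\eqref{eq:Z-bounds}. In particular,
\begin{equation}\label{eq:size2}
\tr\bigl(P(0)T_0\bigr)=nc\,Z(T_0,s)^{1/n}=O(s^2)\;.
\end{equation}

We will repeatedly use the inequality $\tr(AB)\ge n(\det A\det B)^{1/n}$ for positive definite $A$ and $B$. Together with~\eqref{eq:conserved}, it gives
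\[
\frac{d}{d\tau}(\det T)^{1/(2n)}=\frac{(\det T)^{1/(2n)}}{2n}\tr(T^{-1}P^{-1})\ge\frac12\bigl(Z\sqrt{\det T}\bigr)^{-1/n}=\Omega(1)\;.
\]
So $\det T_1=\Omega(\tau_1^{2n})=\Omega(s^{1/2})$. Since $T_1\preceq I\preceq P_1$, we conclude that
\begin{equation}\label{eq:size3}
\|T_1^{-1}\|\le\frac1{\det T_1}=O(s^{-1/2}),\qquad\|P_1\|\le\det P_1=Z(T_1,s)=O(s^{-1/4})\;.
\end{equation}

\paragraph{The range $\tau\ge\tau_1$.}
We can write $Z=\sum_{y\in L^*}e^{-\pi y^\top Ty}\phi(sy)$, where $\phi(\xi)\coloneqq a^{-n/2}\sum_{w\in L^*}e^{-\pi|w-\xi|^2/a}$. The function $\log\phi$ is smooth, even and periodic, so $|\nabla\log\phi(\xi)|=O(|\xi|)$. Hence $|\partial_sF|=O(s\tr D)$. Since $\pi D=-\dot P$,
\begin{equation}\label{eq:tail}
\int_{\tau_1}^\infty|\partial_sF|\,d\tau=O(s\tr P_1)=o(1)\;.
\end{equation}

\paragraph{The range $\tau\le\tau_1$.}
Here we use~\eqref{eq:Z-primal}. The terms with $v=0$ sum to $\theta_L(aI+s^2T^{-1})\ge1$. By~\eqref{eq:size1} and $|v-sx|^2\ge\frac12|v|^2-s^2|x|^2$, for small $s$ every term is at most
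\[
\exp\Bigl(-\frac{\pi a|x|^2}{2}-\frac{\pi|v|^2}{4\tau_1}\Bigr)\;.
\]
So the terms with $v\ne0$ have negligible sum, uniformly in $\tau\le\tau_1$. This remains true after multiplying them by $(|x|^2+|v|^2)\|T^{-1}\|$. In particular,
\begin{equation}\label{eq:Z-small}
1\le\frac{Z(T,s)}{(\det T)^{-1/2}\,\theta_L(aI+s^2T^{-1})}\le1+\text{negligible}\;.
\end{equation}

Let $\langle\cdot\rangle$ denote the average over $(x,v)$ with the weights in~\eqref{eq:Z-primal}. Differentiating $F$ in $s$, and then under scaling of $T$, gives
\[
s\,\partial_sF=2\pi\bigl\langle sx^\top T^{-1}(v-sx)\bigr\rangle,\qquad
-\pi\tr(TD)=-\frac n2+\pi\bigl\langle(v-sx)^\top T^{-1}(v-sx)\bigr\rangle\;.
\]
Therefore $s\,\partial_sF-2\pi\tr(TD)+n=2\pi\langle v^\top T^{-1}(v-sx)\rangle$, which is negligible. Since $\frac{d}{d\tau}\tr(PT)=n-\pi\tr(TD)$, this says that
\[
-s\,\partial_sF=2\frac{d}{d\tau}\tr(PT)-n+\text{negligible}\;.
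\]
Integrating, and using~\eqref{eq:size2} and~\eqref{eq:tail}, we obtain
\begin{equation}\label{eq:sJ}
sJ=2\tr(P_1T_1)-n\tau_1+o(s)\;.
\end{equation}

\paragraph{The two terms in~\eqref{eq:sJ}.}
By~\eqref{eq:conserved}, \eqref{eq:Z-small} and~\eqref{eq:size3},
\begin{equation}\label{eq:first}
\tr(P_1T_1)\ge n(\det T_1)^{1/(2n)}\,\theta_L(aI+s^2T_1^{-1})^{1/n}=ng(\det T_1)^{1/(2n)}-o(s)\;.
\end{equation}

To bound $\tau_1$, define
\[
h(t)\coloneqq\int_0^tr^{-1/2}\,\psi(a+s^2/r)\,dr\;.
\]
By~\eqref{eq:Z-small} and the hypothesis~\eqref{eq:domination}, we have $Z\le(1+\text{negligible})\det h'(T)$ on $[0,\tau_1]$. Hence
\[
\frac{d}{d\tau}(\det h(T))^{1/n}=\frac{(\det h(T))^{1/n}}{n}\tr\bigl(h'(T)h(T)^{-1}P^{-1}\bigr)\ge\Bigl(\frac{\det h'(T)}{Z}\Bigr)^{1/n}\ge1-\text{negligible}\;.
\]
It follows that $\tau_1\le(\det h(T_1))^{1/n}+o(s)$.

Equality at $A=aI$ in~\eqref{eq:domination} means that $\psi(a)=g$. So $\psi(a+s^2/r)=g-\beta(1-e^{-\kappa s^2/r})$. We also have
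\[
\int_0^\infty\frac{1-e^{-\kappa s^2/r}}{\sqrt r}\,dr=2s\sqrt{\pi\kappa}\;,\qquad
\int_t^\infty\frac{1-e^{-\kappa s^2/r}}{\sqrt r}\,dr\le\frac{2\kappa s^2}{\sqrt t}\;.
\]
By~\eqref{eq:size3}, every eigenvalue $t$ of $T_1$ thus satisfies $h(t)+m\le2g\sqrt t$, for a common number $m=2\beta s\sqrt{\pi\kappa}-o(s)$ which is positive when $s$ is small. The geometric mean is superadditive, so $(\det h(T_1))^{1/n}+m\le2g(\det T_1)^{1/(2n)}$. Therefore
\begin{equation}\label{eq:second}
\tau_1\le2g(\det T_1)^{1/(2n)}-2\beta s\sqrt{\pi\kappa}+o(s)\;.
\end{equation}
When we substitute~\eqref{eq:first} and~\eqref{eq:second} into~\eqref{eq:sJ}, the determinants cancel. What remains is $sJ\ge2n\beta s\sqrt{\pi\kappa}-o(s)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rate}}

Apply Proposition~\ref{prop:upper} with $c=s^4$, and then Proposition~\ref{prop:lower} to the same matrix $T_0$. Letting $s\to0$ gives
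\[
2n\beta\sqrt{\pi\kappa}\le2\pi g\tr C\;.
\]
By~\eqref{eq:derivative}, this is the claimed inequality.\qed

\section{Weight distribution of lattice codes}\label{sec:coding}

The passage from Gaussian masses to the statements below is standard. It parallels the arguments for linear codes in~\cite{HSS21,AHO25}.

Given $0<\delta\le\frac1{4\pi}$, define $t_\delta$ by $\mu e^{-\pi t_\delta}=\delta/(1-\delta)$. Then $t_\delta\ge1$, and
\begin{equation}\label{eq:legendre}
\pi t_\delta\,\delta+\log\Theta(t_\delta)=\delta\log\frac{\mu(1-\delta)}{\delta}-\log(1-\delta)=H(\delta)\;.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $w$ be the center of the ball. By the remark after~\eqref{eq:poisson}, the number of lattice points in it is at most
\[
e^{\pi t_\delta\delta n}\sum_{x\in L}e^{-\pi t_\delta|x-w|^2}\le e^{\pi t_\delta\delta n}\,\theta_L(t_\delta)\;.
\]
By Theorem~\ref{thm:main} and~\eqref{eq:legendre}, this is at most $e^{nH(\delta)}$.
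\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decoding}]
An error requires $\langle\sigma G,x\rangle\ge|x|^2/2$ for some nonzero $x\in L$. The union bound gives
\begin{equation}\label{eq:union}
P_{\mathrm B}(L,\sigma)\le\sum_{x\in L\setminus\{0\}}e^{-|x|^2/(8\sigma^2)}=\theta_L\Bigl(\frac1{8\pi\sigma^2}\Bigr)-1\;.
\end{equation}
The first part now follows from Theorem~\ref{thm:main}.

For the second part we may assume that $\delta/(8\sigma^2)\ge H(\delta)$, as otherwise the bound exceeds $1$. Then $1/(8\sigma^2)\ge\pi t_\delta$ by~\eqref{eq:legendre}. Every nonzero $x\in L$ has $|x|^2\ge\delta n$, so the sum in~\eqref{eq:union} is at most
\[
\exp\Bigl(-\Bigl(\frac1{8\sigma^2}-\pi t_\delta\Bigr)\delta n\Bigr)\,\theta_L(t_\delta)\;.
\]
Apply Theorem~\ref{thm:main} and~\eqref{eq:legendre} again.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
By~\eqref{eq:poisson}, the density of $\sigma G$ modulo $L$, divided by the uniform density, is
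\[
\sum_{y\in L^*}e^{-2\pi^2\sigma^2|y|^2}\cos\bigl(2\pi\langle y,w\rangle\bigr)
\]
at the point $w$. Hence $\epsilon_L(\sigma)=\theta_{L^*}(2\pi\sigma^2)-1$. Now apply Corollary~\ref{cor:dilation} to $L^*$.
\end{proof}

\appendix

\section{Proof of Corollary~\ref{cor:dilation}}

We use $2<\mu<2.0007$. For $t\ge1$, Bernoulli's inequality gives
\[
\Theta(t)\le(1+2e^{-\pi t})^{\mu/2}\le\theta_\Z(t)^{1.00035}\;,
\]
which proves the second claim.

For the first, let $b\coloneqq1.0002<1.0001^2$. By Theorem~\ref{thm:main}, and since $\Theta$ is decreasing, it suffices to show that $\Theta(bt)\le\theta_\Z(t)$ for all $t>0$.

If $bt\ge1$, then $\pi(b-1)t\ge\pi(1-1/b)>0.0006>\log(\mu/2)$. Hence $\Theta(bt)\le1+2e^{-\pi t}\le\theta_\Z(t)$.

If $bt<1$, put $v\coloneqq1/(bt)>1$. Then
\[
\Theta(bt)=\sqrt v\,(1+\mu e^{-\pi v}),\qquad\theta_\Z(t)=\sqrt{bv}\;\theta_\Z(bv)\ge\sqrt v\,\bigl(\sqrt b+2e^{-\pi bv}\bigr)\;.
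\]
The required inequality follows from
\[
\mu e^{-\pi v}-2e^{-\pi bv}\le\bigl(\mu-2+2\pi(b-1)v\bigr)e^{-\pi v}\le0.002\,e^{-\pi}<9\cdot10^{-5}<\sqrt b-1\;.
\]
\qed

\end{document}
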